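\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hyp}{\mathbb{H}^2}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cC}{\mathcal{C}}
\numberwithin{equation}{section}

\title{The dynamics of infinite type laminations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which probability preserving flows occur as the geodesic flow along a geodesic lamination of a complete hyperbolic surface. An aperiodic ergodic flow occurs if and only if it is a special flow whose base and roof satisfy the condition $\sum H_n/n^2<\infty$ on the growth of entropy. In particular, the horocycle flow of a closed surface occurs, so laminations can be mixing, while the suspension of a generic transformation does not occur, although it has zero entropy. For transverse measures of possibly infinite length we show that the dynamics detect the genus. Entropy always vanishes in finite genus, whereas every infinite genus surface of the first kind carries every minimal Cantor system.
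\end{abstract}

\section{Introduction}

On a hyperbolic surface of finite type, the dynamics of a measured geodesic lamination are those of an interval exchange. The number of itineraries of leaves grows polynomially \cite{BS}, so the entropy is zero. The geodesic flow along the leaves is never mixing \cite{Katok}. There are only finitely many ergodic transverse measures up to scale.

In infinite type the last statement fails as badly as possible. Bestvina and Rasmussen \cite{BR} describe the cone of transverse measures as an inverse limit. They prove that on any infinite type surface of the first kind, every metrizable Choquet simplex is a base for the cone of some minimal lamination. This settles how many transverse measures there can be, and leaves the other half of the ergodic theory open: which dynamical systems do these measures define? Their theorem might suggest that there is no restriction and that the surface plays no role. We show that both guesses are wrong, and for measures of finite length we find the exact answer.

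Let $X$ be a complete oriented hyperbolic surface without boundary, of any topological type. For a geodesic lamination $\Lambda$ on $X$, let $T^1\Lambda$ be the set of unit vectors tangent to its leaves. A transverse measure of finite length, multiplied by arc length, is a finite measure on $T^1\Lambda$ invariant under the geodesic flow. By a \emph{lamination flow} we mean the geodesic flow on $T^1\Lambda$, for some $X$ and $\Lambda$, with an ergodic invariant probability measure that is not carried by a closed geodesic.

Our answer is in terms of the growth of entropy. For a probability preserving transformation $T$ and a countable partition $\cP$, let $H_n(\cP)$ be the entropy of $\bigvee_{i=0}^{n-1}T^{-i}\cP$. Call $\cP$ \emph{summable} if
\[
\sum_{n=1}^\infty \frac{H_n(\cP)}{n^2}<\infty .
\]
Call $T$ \emph{summable} if its summable partitions generate the $\sigma$-algebra. Call a function \emph{summable} if it takes countably many values and its level sets form a summable partition. Roof functions of special flows are always assumed to be integrable and bounded away from zero.

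\begin{thma}\label{thm:A}
An aperiodic ergodic flow is isomorphic to a lamination flow if and only if it is isomorphic to the special flow over a summable transformation under a summable roof function. In that case the surface may be chosen to be of the first kind.
\end{thma}

\noindent Every aperiodic ergodic flow is a special flow under a roof with two values \cite{Rudolph}, so the whole content of the condition is summability. It holds for a partition with $H_n(\cP)=O(n/\log^{1+\epsilon}n)$, and it forces $H_n(\cP)=o(n/\log n)$. Thus Theorem \ref{thm:A} is a form of the Birman--Series theorem that is valid on every hyperbolic surface, together with its converse. The isomorphism involves no change of time: the given flow becomes motion along the leaves at unit hyperbolic speed.

The class of flows that we obtain is very large, but it is smaller than the class of zero entropy flows.

\begin{thma}\label{thm:B}
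\begin{enumerate}[(a)]
\item Let $\varphi$ be a smooth flow on a closed manifold of dimension at least two which is ergodic for a smooth invariant volume. If $\|D\varphi_t\|$ grows at most polynomially in $t$, then $\varphi$ is isomorphic to a lamination flow.
\item The time-one map of a lamination flow is summable. The suspension of an aperiodic ergodic transformation $T$ under the constant roof $1$ is isomorphic to a lamination flow if and only if $T$ is summable. A generic $T$ is not summable.
\end{enumerate}
\end{thma}

\noindent Part (a) applies to every ergodic unipotent flow on a compact homogeneous space of dimension at least two. Hence there are laminations that are mixing with countable Lebesgue spectrum, like the horocycle flow \cite{Parasyuk}, and laminations that are not loosely Bernoulli, like its Cartesian square \cite{Ratner}.

We next drop the assumption of finite length, so that only the transverse dynamics remain. Given a compact transversal $\tau$, the \emph{first return map} is the partially defined map that takes a vector of $T^1\Lambda$ based on $\tau$ to the next such vector along its leaf. Here the topology of the surface matters.

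\begin{thma}\label{thm:C}
\begin{enumerate}[(a)]
\item Suppose that $X$ has finite genus. For every lamination and every transversal, every invariant probability measure of the first return map has zero entropy.
\item Suppose that $X$ has infinite genus and is of the first kind. Let $S$ be a minimal homeomorphism of a Cantor set $K$. Then there are a minimal oriented lamination $\Lambda$ on $X$, a transversal $\tau$, and a homeomorphism $\Lambda\cap\tau\to K$ that conjugates the first return map along the oriented leaves to the restriction of $S$ to the complement of one point.
\end{enumerate}
\end{thma}

\noindent By the Jewett--Krieger theorem \cite{Krieger}, part (b) realizes every aperiodic ergodic transformation by a uniquely ergodic lamination. So a surface of the first kind carries a lamination of positive entropy exactly when its genus is infinite. On the plane minus a Cantor set every Choquet simplex occurs, but positive entropy does not.

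The closest earlier realization theorems place no hyperbolic constraint on the orbits. Arnoux, Ornstein and Weiss \cite{AOW} model aperiodic transformations by infinite interval exchanges, and aperiodic flows by smooth flows on open surfaces. Lindsey and Trevi\~no \cite{LT} model flows of finite entropy by translation flows. Theorem \ref{thm:C}(b) is a version of these results for laminations, and we prove it with the construction of \cite[Section 6]{BR}. Infinite interval exchanges of positive entropy appear already in \cite{Kamae}, and Blume \cite{Blume} bounds the entropy in terms of the lengths of the intervals; see also \cite[Section 4.4]{DHV}. Theorem \ref{thm:C}(a) is an analogue of Young's theorem on continuous flows on compact surfaces \cite{Young}, for families of curves that need not be orientable.

The necessity in Theorem \ref{thm:A} combines the Birman--Series count with a rounding of return times in the spirit of \cite{Rudolph}. The main new construction is for the converse. We send each orbit out towards the end of a surface, to a distance proportional to the number of bits needed to describe its surroundings. Summability says that these excursions occupy a finite amount of time on average. The exponential divergence of geodesics then leaves just enough room to separate the orbits. To keep exact track of time we use curves orthogonal to the leaves, an idea taken from Thurston's horocyclic foliation \cite{Thurston}.

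The surface in Theorem \ref{thm:A} depends on the flow, and in finite genus we obtain an obstruction and not a classification. We leave the following open.

\begin{quest}
Which lamination flows occur in finite genus? Is every aperiodic ergodic flow with summable time-one map a lamination flow?
\end{quest}

\paragraph{Structure of the paper.}
Section \ref{sec:summable} contains two lemmas on summable partitions. In Section \ref{sec:necessary} we prove that the condition of Theorem \ref{thm:A} is necessary. In Section \ref{sec:height} we convert summability into a cutting and stacking presentation of small exponential growth. In Section \ref{sec:realize} we build a hyperbolic surface from this presentation, which completes the proof of Theorem \ref{thm:A}. Theorem \ref{thm:B} is proved in Section \ref{sec:examples}. Theorem \ref{thm:C} is proved in Section \ref{sec:genus}, which is independent of the other sections.

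\section{Summable partitions}\label{sec:summable}

\begin{conv}
Probability spaces are standard, transformations are invertible, and null sets are ignored. We identify a set $A$ with the partition $\{A,A^c\}$, and a countably valued function with its partition into level sets. The letter $C$ denotes constants that may change from line to line.
\end{conv}

Let $\D=\{1,2,4,8,\ldots\}$ and put
\[
\|\cP\|=\sum_{n\in\D}\frac{H_n(\cP)}{n}.
\]
The ratio $H_n(\cP)/n$ is non-increasing. Therefore $\cP$ is summable exactly when $\|\cP\|<\infty$, and in that case $H_n(\cP)=o(n/\log n)$. The quantity $\|\cdot\|$ is monotone under refinement and subadditive under countable joins. So the summable sets form an algebra, and $T$ is summable exactly when some increasing sequence of finite summable partitions separates points.

We use two standard bounds. A random string of mean length $\ell$ in an alphabet of $N$ letters has entropy at most $(\ell+1)\log(N+1)$. A non-negative integer random variable of mean $\kappa$ has entropy at most $1+\log(1+\kappa)$. Put
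\[
\eta_\kappa(q)=q\bigl(1+\log(1+\kappa/q)\bigr).
\]
This function is increasing and concave, and it is $O(q\log(1/q))$ as $q\to0$.

\begin{lem}\label{lem:error}
Let $f$ be a non-negative integer valued function with $\int f\,d\mu\le\kappa$, and let $E$ be a measurable set.
\begin{enumerate}[(a)]
\item If $f$ vanishes outside $E$, then $H_1(f)\le H_1(E)+\eta_\kappa(\mu(E))$.
\item If $f,f\circ T,\ldots,f\circ T^{n-1}$ are constant on $P\setminus E$ for each atom $P$ of a partition $\xi$, then $H_n(f)\le H(\xi)+\log2+n\,\eta_\kappa(\mu(E))$.
\end{enumerate}
\end{lem}

\begin{proof}
Condition on $\{E,E^c\}$. On $E$, each $f\circ T^i$ has conditional mean at most $\kappa/\mu(E)$.
\end{proof}

\noindent The last term in (b) is bounded when $\mu(E)=O(n^{-2})$. The next lemma provides Rokhlin towers that cost very little entropy.

\begin{lem}\label{lem:marker}
Let $T$ be summable, ergodic and aperiodic. For every $N$ and $\delta>0$ there is a set $A$ of positive measure with $\|A\|\le\delta$ whose return times are all at least $N$.
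\end{lem}

\begin{proof}
Suppose first that some finite summable partition $\cP$ defines a process that is not periodic. Fix a typical point $x$, and let $A_\ell$ be the set of points whose first $\ell$ symbols agree with those of $x$. The name of $x$ is not periodic, so the least return time of $A_\ell$ tends to infinity and $\mu(A_\ell)\to0$.

If $n\ge\ell$ then $H_n(A_\ell)\le H_{2n}(\cP)$. If $n<\ell$, the visits to $A_\ell$ in a window of length $n$ form an arithmetic progression. Indeed, two successive gaps $p,q$ between visits are periods of a word of length $\ell\ge p+q$. By the Fine--Wilf theorem \cite{FW}, $\gcd(p,q)$ is also a period. This forces visits at that spacing, so $p=q$. Hence for all $n$ and $\ell$,
\[
H_n(A_\ell)\le H_{2n}(\cP)+3\log(n+1).
\]
Since also $H_n(A_\ell)/n\le H_1(A_\ell)\to0$, dominated convergence gives $\|A_\ell\|\to0$.

Otherwise every finite summable partition generates a finite cyclic factor. These factors have unbounded order, because together they generate. Let $A_\ell$ be atoms of such factors with orders tending to infinity. Visits to $A_\ell$ again form arithmetic progressions, and the same argument applies.
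\end{proof}

\section{Lamination flows are summable}\label{sec:necessary}

The return time of a lamination to a transversal is real valued. We first show that it can be predicted with high precision from little information, and then round it off.

\begin{defn}
Let $\mu$ be a probability measure with bounded density on $[0,1]^d$. Let $T$ be an ergodic transformation preserving $\mu$, and let $r$ be a roof function. Write $z_i=T^iz$ and $t_i(z)=r(z_0)+\cdots+r(z_{i-1})$. The pair $(T,r)$ is \emph{predictable} if for each $n\in\D$ there are a partition $\xi_n$ and a set $E_n$ such that:
\begin{enumerate}[(i)]
\item $\mu(E_n)=O(n^{-2})$ and $\sum_{n\in\D}H(\xi_n)/n<\infty$;
\item if $z,z'\notin E_n$ lie in one atom of $\xi_n$, then $|z_i-z_i'|\le n^{-3}$ and $|t_i(z)-t_i(z')|\le n^{-3}$ for $0\le i\le n$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:predict}
Every lamination flow is the special flow of a predictable pair.
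\end{prop}

\begin{proof}
Choose $v_0$ in the support of the invariant measure. Let $\tau$ be a short embedded geodesic arc orthogonal to $v_0$, with midpoint at the base of $v_0$. Leaves meeting $\tau$ do not cross the leaf of $v_0$, so they are nearly orthogonal to $\tau$. Let $Z$ be the set of vectors of $T^1\Lambda$ based on $\tau$ that point to the same side as $v_0$. We call such crossings of $\tau$ \emph{positive}.

The flow is the special flow over the return map $T$ of $Z$, with its normalized flux measure $\mu$. The return time $r$ is integrable and bounded away from zero. The measure $\mu$ has no atoms, since an atom would give a closed leaf. Order $Z$ along $\tau$, and identify $(Z,\mu)$ with Lebesgue measure on $[0,1]$ by the distribution function.

Fix a lift $\tilde\tau$ in $\Hyp$. For $\gamma\in\pi_1(X)\setminus\{1\}$, let $Z_\gamma$ be the set of vectors whose lifted forward ray crosses $\gamma\tilde\tau$ positively. Leaves are disjoint, and so are the translates of $\tilde\tau$. It follows that:
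\begin{itemize}
\item $Z_\gamma$ is an interval of $Z$, and following the leaves to $\gamma\tilde\tau$ maps it onto an interval of $Z$, preserving the order;
\item all rays from $Z_\gamma\cap Z_{\gamma'}$ meet $\gamma\tilde\tau$ and $\gamma'\tilde\tau$ in the same order.
\end{itemize}

Fix $n\in\D$ and put $R=\sqrt n$. By comparing areas, at most $Ce^R$ translates $\gamma\tilde\tau$ come within distance $R+2|\tau|$ of $\tilde\tau$. The corresponding intervals $Z_\gamma$ cut $Z$ into at most $Ce^R$ pieces. Suppose that a piece contains a vector with $r\le R$, which first returns through $\gamma\tilde\tau$. Every ray from that piece crosses $\gamma\tilde\tau$ within time $R+2|\tau|$. By the second property above, this is its first return. Thus $T$ is a translation on the piece. Call such pieces \emph{short} and the others \emph{long}. On a long piece $r>R$.

Subdivide the pieces into $N\le C(e^R+n^4)$ intervals, each of measure and of hyperbolic diameter at most $n^{-4}/2$. A \emph{word} is a sequence of these intervals $(I_0,\ldots,I_j)$, with $I_0,\ldots,I_{j-1}$ short, which is the itinerary of a set of positive measure. The $T^j$-images of the sets with these itineraries are disjoint intervals. Extending the words by one step therefore increases their number by at most $N$. So there are at most $(n+1)^2N$ words with $j\le n$.

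Let $E_n$ be the set where $r(z_i)>n^3$ for some $i<n$. By Markov's inequality $\mu(E_n)=O(n^{-2})$. Make $E_n$ an atom of $\xi_n$. For $z\notin E_n$, cut the sequence $z_0,\ldots,z_n$ after each $i<n$ for which $z_i$ lies in a long piece. Let $\xi_n$ record the word of each resulting block, and the integer $\lfloor n^4r(z_i)\rfloor$ at each cut.

These data determine each $z_i$ to within $n^{-4}$. They also determine each $r(z_i)$ to within $n^{-4}$: at a short step it is the distance between two points, on $\tilde\tau$ and on a known translate, and each point is known to within $n^{-4}/2$. This gives (ii). The mean number of cuts is at most $n\mu(r>R)$, so
\[
H(\xi_n)\le C\bigl(1+n\mu(r>R)\bigr)(R+\log n).
\]
Hence
\[
\sum_{n\in\D}\frac{H(\xi_n)}n\le C\sum_{n\in\D}\Bigl(\frac1{\sqrt n}+\sqrt n\,\mu(r>\sqrt n)\Bigr)\le C+C\int r\,d\mu<\infty. \qedhere
\]
\end{proof}

\begin{prop}\label{prop:round}
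If $(T,r)$ is predictable, then $T$ is summable and $r$ is cohomologous to a summable roof function.
\end{prop}

\begin{proof}
Let $A$ be a coordinate half-space. The set where some $z_i$, $i\le n$, is within $n^{-3}$ of $\partial A$ has measure $O(n^{-2})$. Lemma \ref{lem:error} gives $H_n(A)\le H(\xi_n)+C$ for $n\in\D$. Such half-spaces generate, so $T$ is summable.

We now round the roof. Let $r\ge a>0$, and put $\delta_j=a2^{-j-3}$ for $j\ge0$. Let $Z_0$ be the whole space. Let $Z_1\supset Z_2\supset\cdots$ be half-spaces defined by upper bounds on the first coordinate, with positive measures tending to zero. These will be chosen below. The \emph{level} of $z$ is the largest $j$ with $z\in Z_j$.

Let $\lambda_j(z)$ be the flow time that has elapsed since the last visit to $Z_j$, so that $\lambda_j=0$ on $Z_j$. Choose independent uniform $\theta_j\in[0,1)$ and define
\[
\sigma_j=\lambda_{j+1}-\lambda_j,\qquad
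e_j=\delta_j\lfloor\sigma_j/\delta_j+\theta_j\rfloor-\sigma_j,\qquad
u=\sum_{j\ge0}e_j .
\]
Then $|u|\le a/4$, so $r'=r+u\circ T-u$ is a roof function cohomologous to $r$.

Suppose that $Tz$ has level $k$. Then $\sigma_j(Tz)=0$ for $j<k$, and $\sigma_j(Tz)=\sigma_j(z)$ for $j>k$. Also $\sigma_k(Tz)=r(z)+\sum_{j\le k}\sigma_j(z)$. Therefore
\begin{equation}\label{eq:round}
r'(z)=r(z)+\sum_{j\le k}\bigl(e_j(Tz)-e_j(z)\bigr)\in\delta_k\Z .
\end{equation}
Let $f_k(z)=r'(z)/\delta_k$ if $Tz$ has level $k$, and $f_k(z)=0$ otherwise. This function is integer valued, and $\int f_k\le\delta_k^{-1}\int r$. We claim that
\begin{equation}\label{eq:fk}
\E_\theta\, H_n(f_k)\le H(\xi_n)+C_k\log(2n)\qquad(n\in\D),
\end{equation}
where $C_k$ does not depend on the choice of the sets $Z_j$.

To see this, refine $\xi_n$ by recording $\lambda_1(z),\ldots,\lambda_{k+1}(z)$ modulo $\delta_0$ to within $n^{-3}$. This adds at most $C_k\log(2n)$ to its entropy. Enlarge $E_n$ by the points $z$ such that, for some $i\le n$, one of the following holds:
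\begin{itemize}
\item $z_i$ is within $n^{-3}$ of the boundary of one of $Z_1,\ldots,Z_{k+1}$;
\item for some $j\le k$, $\sigma_j(z_i)$ is within $4n^{-3}$ of a jump of $\sigma\mapsto\lfloor\sigma/\delta_j+\theta_j\rfloor$.
\end{itemize}
The enlarged set has expected measure at most $C_kn^{-2}$.

Take $z,z'$ outside this set and in the same refined atom. Up to time $n$ they visit $Z_1,\ldots,Z_{k+1}$ simultaneously. So for $j\le k$ and $i\le n$, the numbers $\sigma_j(z_i)$ and $\sigma_j(z_i')$ agree modulo $\delta_0$ to within $4n^{-3}$. As a function of $\sigma_j$, the error $e_j$ has period $\delta_j$ and has slope $-1$ between jumps. Hence $|e_j(z_i)-e_j(z_i')|\le4n^{-3}$.

By \eqref{eq:round}, we get $f_k(z_i)=f_k(z_i')$ for all $i<n$ as soon as $(8k+10)n^{-3}<\delta_k$. For such $n$, \eqref{eq:fk} follows from Lemma \ref{lem:error}(b) and the concavity of $\eta_\kappa$. For the finitely many remaining $n$, use $H_n(f_k)\le nH_1(f_k)\le C_k$.

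By Lemma \ref{lem:error}(a), $H_n(f_k)/n\le H_1(f_k)$ tends to zero as $\mu(Z_k)\to0$, uniformly in all other choices. By \eqref{eq:fk} and dominated convergence, we may choose $Z_1,Z_2,\ldots$ in turn so that $\E_\theta\|f_k\|\le2^{-k}$ for $k\ge1$. Also $\E_\theta\|f_0\|<\infty$. Thus for some $\theta$ we have $\|r'\|\le\sum_k\|f_k\|<\infty$.
\end{proof}

\noindent Cohomologous roofs give isomorphic special flows. So the two propositions prove the necessity in Theorem \ref{thm:A}.

\section{Height functions}\label{sec:height}

Let $T$ be an ergodic transformation of $(\Omega,\mu)$. A \emph{height function} is an essentially unbounded measurable function $\rho:\Omega\to\{0,1,2,\ldots\}$ with $|\rho\circ T-\rho|\le1$. An \emph{$R$-run} is a maximal segment of an orbit on which $\rho\le R$. Runs are finite by ergodicity. An $R$-run begins and ends at height $R$, and its two neighbors have height $R+1$. We will use $\rho$ to measure how far an orbit has travelled out in the surface, so we want few kinds of $R$-runs.

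\begin{prop}\label{prop:columns}
Let $T$ be summable, ergodic and aperiodic, let $r$ be a summable function, and let $\epsilon>0$. There are a height function $\rho$, finite sets $\cC_R$ of \emph{columns}, and a measurable assignment of a column in $\cC_R$ to each $R$-run, with the following properties.
\begin{enumerate}[(i)]
\item The column of an $R$-run determines its length, the values of $\rho$ and $r$ along it, and the columns of the $(R-1)$-runs that it contains.
\item A point is determined by the columns of the $R$-runs through it, together with its positions in these runs, for all large $R$.
\item The sum of the lengths of the columns in $\cC_R$ is $O(e^{\epsilon R})$.
\end{enumerate}
\end{prop}

\begin{proof}
We first place markers at every dyadic scale. By Lemma \ref{lem:marker}, choose sets $A_k$, $k\ge0$, with return times at least $2^k$ and with $\|A_k\|\le2^{-k}$. Let $M_k$ be the set of points for which the time since the last visit to $A_k$ is a multiple of $2^k$, possibly zero, and the time until the next visit is at least $2^k$. The return times of $M_k$ lie in $[2^k,2^{k+1})$. In particular $M_0=\Omega$.

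For $i\le k$, the $M_i$-name of length $2^k$ is determined by the $A_i$-name of length $2^{k+1}$ and one residue modulo $2^i$. Hence
\[
\sum_k2^{-k}H_{2^k}(M_0\vee\cdots\vee M_k)\le2\sum_i\|A_i\|+\sum_kk(k+1)2^{-k}<\infty .
\]
Let $\cP_j$ be an increasing sequence of summable partitions that separates points, with $r$ constant on the atoms of each. Put $\cQ_k=\cP_{j(k)}\vee M_0\vee\cdots\vee M_k$. If $j(k)$ increases to infinity slowly enough, then
\begin{equation}\label{eq:Q}
\sum_k2^{-k}H_{2^k}(\cQ_k)<\infty .
\end{equation}

Next we give each marker a height proportional to the Shannon code length of its surroundings. For $y\in M_k$, let $W_k(y)$ be the $\cQ_k$-name of $y$ on the time interval $[-8\cdot2^k,8\cdot2^k]$. Let $\pi_k(x)$ be the last visit to $M_k$ at or before $x$, and let $p_k$ be the distribution of $W_k\circ\pi_k$ under $\mu$. Put $\epsilon'=\epsilon/3$ and
\[
L_k(y)=\Bigl\lceil\frac{k-\log p_k(W_k(y))}{\epsilon'}\Bigr\rceil\qquad(y\in M_k).
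\]
The return times of $M_k$ are at least $2^k$. Moreover, $W_k\circ\pi_k$ is determined by the $\cQ_k$-name on $[-10\cdot2^k,8\cdot2^k]$. Thus
\[
2^k\int_{M_k}-\log p_k(W_k)\,d\mu\le H(W_k\circ\pi_k)\le19\,H_{2^k}(\cQ_k).
\]
Since $\mu(M_k)\le2^{-k}$, \eqref{eq:Q} gives $\sum_k\int_{M_k}L_k\,d\mu<\infty$. Define
\begin{equation}\label{eq:rho}
\rho(x)=\sup\{L_k(T^ix)-|i| : k\ge0,\ T^ix\in M_k\}.
\end{equation}
The expected number of positive terms is at most $2\sum_k\int_{M_k}L_k\,d\mu$, so $\rho$ is finite almost everywhere. It is non-negative, it changes by at most one at each step, and it is at least $k/\epsilon'$ on $M_k$. So $\rho$ is a height function.

For an $R$-run $J$, let $k(J)$ be the largest $k$ such that $J$ meets $M_k$. The \emph{column} of $J$ consists of $k(J)$, the values of $\rho$ along $J$, and the $\cQ_{k(J)}$-name of $J$. Property (i) holds because the $\cQ_k$ increase and record the markers. As $R\to\infty$, the $R$-runs through a point exhaust its orbit, so $k(J)\to\infty$. This gives (ii).

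It remains to count the columns. Let $k=k(J)$, and let $y$ be the first point of $J$ in $M_k$. Since $J$ misses $M_{k+1}$, its length is less than $2^{k+2}$. Since $L_k(y)\le R$, we have $k\le\epsilon'R$ and $p_k(W_k(y))\ge e^{k-\epsilon'R}$. So there are at most $e^{\epsilon'R-k}$ possibilities for $W_k(y)$, and at most $4^{k+2}$ for the endpoints of $J$ relative to $y$.

These data determine the $\cQ_k$-name of $J$. They also determine $L_i$ at each point of $J\cap M_i$ with $i<k$, since the window of such a point lies inside the window of $y$. There are at most four points of $J\cap M_k$, and so at most $(R+1)^4$ possibilities for their values of $L_k$.

Markers outside $J$ need not be recorded. Indeed $\rho=R+1$ at both neighbors of $J$. So on $J$, the function $\rho$ is the maximum of the terms of \eqref{eq:rho} that come from markers in $J$, and of $R+1$ minus the distance to the complement of $J$. The column is therefore determined. The total length of the columns is at most
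\[
\sum_{k\le\epsilon'R}e^{\epsilon'R-k}\,8^{k+2}(R+1)^4\le C(R+1)^4\,8^{\epsilon'R}=O(e^{\epsilon R}). \qedhere
\]
\end{proof}

\section{Realizing summable flows}\label{sec:realize}

We now prove the sufficiency in Theorem \ref{thm:A}. Let $T$ be summable, ergodic and aperiodic, and let $r\ge a>0$ be a summable roof function. Apply Proposition \ref{prop:columns} with $\epsilon=a/2$, and discard the columns that occur with probability zero. A column $b\in\cC_R$ has \emph{level} $R$. Its \emph{duration} $h_b$ is the sum of the values of $r$ along it.

The proof has three steps. We assemble the columns into a foliated surface $Y$. We give $Y$ a hyperbolic structure in which the leaves are unit speed geodesics. Finally we embed $Y$ in a complete surface.

\subsection{A surface made of columns}

An \emph{occurrence} of $b\in\cC_R$ is a column $b'\in\cC_{R+1}$ together with an $R$-run in $b'$ whose column is $b$. Order the occurrences of each column arbitrarily. A \emph{gap} of level $R$ is a pair of consecutive occurrences of a column of level $R$. By Proposition \ref{prop:columns}(iii),
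\begin{equation}\label{eq:gaps}
\#\{\text{gaps of level }R\}=O(e^{aR/2}).
\end{equation}

Let $K_b$ be the set of infinite sequences consisting of an occurrence of $b$ in some $b'$, an occurrence of $b'$ in some $b''$, and so on. Order it lexicographically. Each run with column $b$ determines a point of $K_b$, and is determined by it. Every finite initial sequence is realized by a set of runs of positive measure, and $\mu$ has no atoms. So $K_b$ is a Cantor set.

Insert an interval between each pair of adjacent points of $K_b$. This gives a closed interval $I_b$. It is the union, in order, of a copy of $I_{b'}$ for each occurrence of $b$ in a column $b'$, and of one interval for each gap of $b$.

Put $Q_b=[0,h_b]\times I_b$. We call the first coordinate \emph{time}, and lines parallel to it \emph{horizontal}. For each occurrence of $b$ in $b'$, identify the strip $[0,h_b]\times I_{b'}\subset Q_b$ with the part of $Q_{b'}$ that lies over the time interval of the occurrence. Let $Y$ be the resulting space, and let $Y_R$ be the union of the rectangles of level at most $R$. We also use the word \emph{gap} for the strip of $Q_b$ between two consecutive occurrences.

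\begin{lem}\label{lem:YR}
The space $Y_R$ is a compact surface. It is the union of the disjoint rectangles $Q_b$, $b\in\cC_R$, and of the gaps of level less than $R$. These gaps are attached along their horizontal sides to pairwise disjoint closed segments in the horizontal sides of the rectangles. The components of $Y_R$ are $\pi_1$-injective in $Y$.
\end{lem}

\begin{proof}
We use induction on $R$. The rectangles of level $R$ are filled by the gaps of level $R$ and by pieces of the rectangles of level $R+1$. Consider a horizontal side of $Q_{b'}$, where $b'\in\cC_{R+1}$. Over an $R$-run in $b'$, this side is either the side of one gap of level $R$, or a whole side of a rectangle of level $R$. Different $R$-runs are separated by time at least $a$, so the attaching segments remain disjoint.

The surface $Y_{R+1}$ is obtained from $Y_R$ by adding the parts of the $Q_{b'}$ that lie over points of height $R+1$. These are rectangles attached along zero, one or two vertical sides. Up to homotopy this enlarges a graph, which proves the last claim.
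\end{proof}

Thus $Y$ is a surface with boundary, foliated by horizontal lines, and its fundamental group is free. A point $(x,s)$ of the special flow determines a point of $Y$ as follows. For $R\ge\rho(x)$, let $b$ be the column of the $R$-run through $x$. Take the point of $Q_b$ whose first coordinate is the time elapsed since the start of this run, and whose second coordinate is the point of $K_b$ given by the run. This does not depend on $R$.

By Proposition \ref{prop:columns}(ii) the resulting map to $Y$ is injective. It takes the special flow to horizontal motion at unit speed. A typical orbit meets every $Q_b$, so $Y$ is connected.

\subsection{The hyperbolic structure}

A normal Jacobi field along a geodesic of $\Hyp$ is a combination of $e^t$ and $e^{-t}$. So a strip foliated by geodesics can be specified by two measures on a transversal.

Let $\alpha,\beta$ be finite non-atomic measures of full support on a closed interval $I$. Let $g:I\to \mathrm{SL}_2(\R)$ be a solution of
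\[
dg=g\begin{pmatrix}0&d\beta\\ d\alpha&0\end{pmatrix},
\qquad\text{and put}\qquad F(t,x)=g(x)(ie^t)
\]
in the upper half-plane. Parametrized by $\alpha+\beta$, this is a linear differential equation with bounded coefficients. Each curve $F(\cdot,x)$ is a unit speed geodesic.

For $x<x'$ the matrix $g(x)^{-1}g(x')$ has positive entries, so it maps $[0,\infty]$ into $(0,\infty)$. Hence these geodesics are disjoint and move monotonically with $x$. It follows that $F$ is a homeomorphism from $\R\times I$ onto a closed strip between two geodesics.

Up to an orientation preserving isometry, $F$ depends only on the measures $\nu_t=e^t\alpha+e^{-t}\beta$. The construction commutes with restriction to a subinterval. It also commutes with a shift of time, as one sees by conjugating with a diagonal matrix.

Consider a gap $G$ of a column of duration $h$, written as $[0,h]\times[0,1]$. Give it the measures
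\begin{equation}\label{eq:width}
\nu_t=w\cosh(t-h/2)\,ds,\qquad\text{where}\quad\sinh(w/2)\sinh(h/2)=1 .
\end{equation}
Every interval inserted in $I_b$ is a cross-section of a gap, since $Q_b$ may be traversed by gaps of its own or higher level. Transport the measures \eqref{eq:width} to these intervals with the appropriate shift of time, and give $K_b$ measure zero. This defines non-atomic measures $\nu_t=e^t\alpha_b+e^{-t}\beta_b$ on $I_b$, where $\alpha_b$ and $\beta_b$ have full support.

\begin{lem}
The measures $\alpha_b$ and $\beta_b$ are finite.
\end{lem}

\begin{proof}
Let $b$ have level $R_0$, and fix $t\in[0,h_b]$. Let $G$ be a gap of a column $c$ of level $R\ge R_0$ and duration $h$. The gap crosses $\{t\}\times I_b$ once for each $R_0$-run in $c$ with column $b$. These crossings happen at times $u\in[0,h]$ that are at least $a$ apart. They are at least $a(R-R_0)$ from both $0$ and $h$, because $c$ begins and ends at height $R$ and $\rho$ changes by at most one per step.

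Since $w\le2/\sinh(h/2)$, the crossing at time $u$ has mass
\[
w\cosh(u-h/2)\le\frac{2\,(e^{-u}+e^{-(h-u)})}{1-e^{-a}} .
\]
So $G$ contributes at most $Ce^{-a(R-R_0)}$ to $\nu_t(I_b)$. By \eqref{eq:gaps}, the sum over all gaps converges.
\end{proof}

We obtain charts $F_b:Q_b\to\Hyp$. They agree up to isometry on the identified strips, so they define a hyperbolic structure on $Y$. Its horizontal lines are geodesics, parametrized by time.

\subsection{Embedding in a complete surface}

The boundary of $Y$ is not convex, so it is not automatic that the holonomy is discrete. The widths in \eqref{eq:width} were chosen to make it so.

\begin{prop}\label{prop:dev}
The developing map $\widetilde Y\to\Hyp$ is injective.
\end{prop}

\begin{proof}
We first describe a developed gap. If time is measured from its middle, then $\alpha=\beta=(w/2)\,ds$, and $g(s)$ is a translation through distance $ws$ along a geodesic. So the gap is a union of geodesic segments of length $h$, each orthogonally bisected by one geodesic segment of length $w$. Call the complete geodesic containing its middle horizontal line $s=1/2$ the \emph{wall} of the gap.

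Let $\sigma$ be a horizontal side of the gap, let $\ell$ be the complete geodesic containing $\sigma$, and consider nearest point projection to $\ell$. This projection is $1$-Lipschitz and collapses the bisecting segment to the midpoint of $\sigma$. So it maps the gap into $\sigma$.

The wall is at distance $w/2$ from $\ell$. By the formula for a quadrilateral with three right angles and one ideal vertex, its projection is an open segment about the midpoint of $\sigma$ whose radius $d$ satisfies $\sinh(w/2)\sinh d=1$. Thus $d=h/2$. So the closed half-plane beyond the wall also projects into $\sigma$.

Any two points of $\widetilde Y$ lie in one component of the preimage of some $Y_R$. By Lemma \ref{lem:YR}, this component is a tree of rectangles joined by gaps. Cut each gap along its middle line. Each resulting piece is a rectangle with half-gaps attached. The rectangle develops injectively into a strip between two geodesics. The half-gaps lie outside the interior of this strip, and those on a given side project to their attaching segments, which are disjoint. Therefore:
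\begin{itemize}
\item each piece develops injectively;
\item the closed half-planes beyond its walls are pairwise disjoint;
\item the piece meets each of these half-planes only in the corresponding middle line.
\end{itemize}
Adjacent pieces lie on opposite sides of their common wall. By induction along the tree, everything beyond a middle line develops into the open half-plane beyond its wall. So the whole tree develops injectively.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Necessity was proved in Section \ref{sec:necessary}. For sufficiency, let $\Gamma<\mathrm{PSL}_2(\R)$ be the holonomy group of $Y$. Choose an open disk in $\widetilde Y$ whose deck translates are pairwise disjoint. By Proposition \ref{prop:dev}, its developed translates are also pairwise disjoint. So the holonomy is faithful and discrete, and $\Gamma$ is free. Moreover $Y$ injects into the complete hyperbolic surface $X_0=\Hyp/\Gamma$.

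The orbits of the special flow map to disjoint simple complete geodesics of $X_0$, traversed at unit speed. The closure of their union is a geodesic lamination $\Lambda$. Sending a point of the flow to its velocity vector gives an injective, measurable, equivariant map to $T^1\Lambda$. Pushing forward the invariant measure, we obtain a lamination flow isomorphic to the given flow.

Typical orbits are recurrent in both directions, so $\Lambda$ lies in the convex core of $X_0$. If $X_0$ is not of the first kind, let $X$ be the double of this core along its geodesic boundary. Then $X$ is complete and contains $\Lambda$. Its universal cover is tiled by lifts of the two copies of the core, and each tile is the convex hull of the limit set of its stabilizer. So $X$ is of the first kind.
\end{proof}

\section{Examples and non-examples}\label{sec:examples}

\begin{proof}[Proof of Theorem \ref{thm:B}(a)]
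Suppose that $\|D\varphi_t\|\le C(1+|t|)^p$. Let $Z$ be a small closed cube of codimension one, transverse to the flow. The flux measure on $Z$ has bounded density, and $\varphi$ is the special flow over the return map $T$ under the return time $r$. By Proposition \ref{prop:round} and Theorem \ref{thm:A}, it is enough to show that $(T,r)$ is predictable.

Let $E_n$ be the set of $z\in Z$ such that either $t_n(z)>n^3$, or the orbit of $z$ comes within $n^{-5}$ of $\partial Z$ before time $n^3+1$. The first event has measure $O(n^{-2})$ by Markov's inequality. The points that come within $\delta$ of $\partial Z$ during a given unit time interval have volume $O(\delta)$. So the second event also has measure $O(n^{-2})$.

Let $\xi_n$ divide $Z$ into cubes of side about $cn^{-3p-6}$, where $c>0$ is small. Orbits that start in the same cube stay within $O(cn^{-6})$ of each other until time $n^3+1$. Outside $E_n$ their crossings of $Z$ therefore match, with errors $O(cn^{-6})$ in position and in time. Since $H(\xi_n)=O(\log 2n)$, the pair is predictable.
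\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(b)]
By Theorem \ref{thm:A}, write a lamination flow as a special flow over a summable transformation under a summable roof. Apply Proposition \ref{prop:columns} with $\epsilon=1$. Let $D$ be the set of points that have a given position in a given column of level $R_0$. Let $B=D\times[s_1,s_2)$ be a subset of the flow space. Such sets generate the $\sigma$-algebra. We show that $B$ is summable for the time-one map.

Let $R\ge R_0$, and consider an orbit segment of duration $n$. Each $R$-run starts at height $R$, so the expected number of $R$-runs that the segment meets is at most $1+Cn\mu(\rho=R)$. For each run in which it meets $B$, record the column, the position in the column of the first such visit, and the starting time of this visit to within $n^{-3}$.

These data determine all times of entry to and exit from $B$ to within $n^{-3}$. So they determine the $B$-name at integer times, outside a set of measure $O(n^{-2})$. By Lemma \ref{lem:error},
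\[
H_n(B)\le C\bigl(1+n\mu(\rho=R)\bigr)(R+\log2n).
\]
For large $n\in\D$, choose $R\in[\sqrt n,2\sqrt n]$ minimizing $\mu(\rho=R)$. Then
\[
\frac{H_n(B)}n\le\frac C{\sqrt n}+C\mu\bigl(\sqrt n\le\rho\le2\sqrt n\bigr),
\]
and the sum over $n\in\D$ converges.

Now consider the suspension of $T$ under the roof $1$. If $T$ is summable, this is a lamination flow by Theorem \ref{thm:A}. Conversely, its time-one map is $T\times\mathrm{id}$ on $\Omega\times[0,1)$. Since conditioning decreases entropy, a summable partition for this map restricts to a summable partition for $T$ on almost every fiber. A sequence that separates points does so on almost every fiber. So if the suspension is a lamination flow, then $T$ is summable.

Finally, let $T$ be summable. Any finite partition can be approximated in measure by a summable partition $\cP$, and $H_n(\cP)=o(n/\log n)$. By Markov's inequality, for every $\delta>0$ the names of length $n$ of the original partition are covered, outside a set of measure $\delta$, by $\exp(o(n/\log n))$ balls of normalized Hamming radius $\delta$. That is, the upper slow entropy of $T$ in the sense of \cite{KT} is zero at the scale $\exp(tn/\log n)$. Adams \cite[Theorem 1]{Adams} proves that at any subexponential scale, a generic transformation in the weak topology has infinite upper slow entropy. So a generic transformation is not summable.
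\end{proof}

\section{Entropy and genus}\label{sec:genus}

\subsection{Finite genus}

The proof of Theorem \ref{thm:C}(a) uses only that leaves do not cross. Euler's formula gives one bound on the entropy for all transversals, and inducing improves this bound to zero.

\begin{proof}[Proof of Theorem \ref{thm:C}(a)]
Let $g$ be the genus, let $T$ be the first return map to $\tau$, and let $\nu$ be an invariant probability measure. By the ergodic decomposition we may assume that $\nu$ is ergodic. We may also assume that it has no atoms, since otherwise it is periodic.

Cut $\tau$ into $N=2^j$ arcs, each carrying mass $1/N$. Let $\xi_N$ record the arc on which a vector is based and the side of $\tau$ to which it points. Then $H(\xi_N)\ge\log N$, and the partitions $\xi_N$ increase to the full $\sigma$-algebra.

For each unordered pair of distinct arcs that is joined by a first return segment of a leaf, choose one such segment. The chosen segments have disjoint interiors, which miss $\tau$. In each arc, collapse a closed subarc containing the chosen endpoints to a point. This gives a graph embedded in $X$ with $N$ vertices and with no loops or multiple edges. By Euler's formula it has at most $3N+6g$ edges.

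Hence $\xi_N\vee T^{-1}\xi_N$ has at most $4(N+2(3N+6g))=28N+48g$ atoms. So
\[
h_\nu(T,\xi_N)\le H(\xi_N\vee T^{-1}\xi_N)-H(\xi_N)\le\log(28+48g/N).
\]
Letting $N\to\infty$ gives $h_\nu(T)\le\log28$.

The same bound holds for the first return map to a subarc of $\tau$ of mass $q>0$. By Abramov's formula, that map has entropy $h_\nu(T)/q$. Thus $h_\nu(T)\le q\log28$, and $q$ can be arbitrarily small.
\end{proof}

\subsection{Infinite genus}

We recall the construction of \cite[Section 6]{BR}. Let $X$ be of the first kind, and let $X_0\subset X_1\subset\cdots$ be an exhaustion by finite area subsurfaces with geodesic boundary. (A topological exhaustion by finite type subsurfaces can be straightened to such a one.) Let $A_n$ be a finite family of disjoint, essential, pairwise non-homotopic arcs in $X_n$ with endpoints on $\partial X_n$. Suppose that each arc of $A_{n+1}$, when pulled tight, meets $X_n$ in arcs homotopic to members of $A_n$, and that it traverses every member. Then the geodesics that meet each $X_n$ only in arcs homotopic to members of $A_n$ form a minimal lamination.

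In the universal cover, the ends of a nested sequence of lifts of these arcs cut off two nested sequences of intervals in the circle. Each sequence shrinks to a point, so the nested lifts determine exactly one leaf.

\begin{proof}[Proof of Theorem \ref{thm:C}(b)]
By \cite{HPS}, there is a refining sequence of clopen Kakutani--Rokhlin partitions of $K$ that generates the topology and whose tops shrink to a single point $z_0$. We may take the zeroth partition to be the single tower $K$ of height one. Passing to a subsequence, each tower $v$ of stage $n+1$ traverses every tower of stage $n$. Let $\omega(v)$ be the word listing the towers that it traverses, in order.

Fix an end of $X$ that is accumulated by genus. We construct an exhaustion $X_n$ in which one boundary curve $c_n$ cuts off this end. We also construct an oriented arc $\ell_v\subset X_n$, with endpoints on $c_n$, for each tower $v$ of stage $n$. Start with any such $X_0$ of positive genus and one essential arc.

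Given stage $n$, take a separate parallel copy of $\ell_u$ for each letter $u$ of each word $\omega(v)$. In an annulus attached to $c_n$ on the outside, join the end of each copy to the start of the copy for the next letter. Join the two loose ends of each word to the outer boundary of the annulus. Remove all crossings by adding handles, and let each new segment also run over a handle of its own.

The component of $X\setminus X_n$ bounded by $c_n$ has infinite genus, so this annulus with handles embeds in it. Choose $X_{n+1}$ to contain the result and an arbitrarily large finite type subsurface. Extend the loose ends in parallel to $c_{n+1}$. This defines disjoint arcs $\ell_v$ for the towers of stage $n+1$.

Each new segment meets the meridian of its own handle once, and no other segment meets that meridian. So the new segments are essential, and the arcs $\ell_v$ are essential and pairwise non-homotopic. These arcs form no bigons with the curves $\partial X_m$, $m\le n$, so pulling them tight does not change their itineraries. We obtain a minimal lamination $\Lambda$, whose leaves are oriented by the arcs.

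Let $\tau$ cross each arc of $\Lambda\cap X_0$ once. A point of $\Lambda\cap\tau$ determines, for each $n$, an arc $\ell_v$ and one of its passages through $X_0$. Equivalently, it determines a floor of the tower $v$. These floors are nested, and they depend locally constantly on the point. Conversely, a nested sequence of floors gives a nested sequence of lifted arcs through a fixed lift of $X_0$, and so exactly one point of $\Lambda\cap\tau$. This is a continuous bijection $\Lambda\cap\tau\to K$, and hence a homeomorphism.

Moving to the next passage through $X_0$ moves up one floor in any tower in which the point is not at the top. So the first return map agrees with $S$ away from $z_0$. The forward ray from $z_0$ never returns to $\tau$.
\end{proof}

\end{document}
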